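\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\ga{\gamma}
\def\eps{\varepsilon}
\def\EE{{\mathbf E}}
\def\VV{{\mathbf V}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\GG{{\mathcal G}}
\def\AA{{\mathcal A}}
\def\LL{{\mathcal L}}
\def\Ex{{\mathbb E}}
\def\wtd{\widetilde}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Exclusion processes on networks]{Hydrodynamic limit of asymmetric exclusion processes on networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hydrodynamic limit of the asymmetric simple exclusion process is established on any finite network. The vertices may have any degree and carry arbitrary local jump, creation and annihilation rates. The limit is deterministic and solves Burgers' equation on each arc, with a vector valued flux limiter at each vertex. The uniqueness proof adapts the arc by arc approach of \cite{CS}, and the analysis requires no knowledge of the invariant measures at the vertices. We also show that the flux limiter gives the limit of the stationary currents in large open junctions, and we compute it for totally asymmetric merges and diverges.
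\end{abstract}

\maketitle

{\small\noindent{\bf AMS Subject Classification:} 60K35, 35L65, 35R02, 82C22.}

\section{Introduction}

Asymmetric exclusion processes on networks have served for some twenty years as models of road traffic and of transport by molecular motors, see \cite{BPB,EPK,NKP,PK}. Their large scale behavior is customarily obtained from a mean field closure at the vertices, and then tested against simulations.

The underlying mathematical problem is the hydrodynamic limit, namely to prove that on the Euler scale the density of particles follows a deterministic law. On the line this law is Burgers' equation, see \cite{Rez,BGRS}. The limit is also known in the presence of a slow bond \cite{Sep}, of a more general local perturbation \cite{Ba04}, of discontinuous rates \cite{GKS} and of open boundaries \cite{Ba12}. None of these works allows branching. We know of no such result for a vertex where three or more arcs meet, not even for two totally asymmetric lanes merging into one.

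There are several obstacles. The invariant measures near a vertex are unknown. The height functions of the arcs no longer glue into a single function, so that the variational method of \cite{Sep} and the theory of flux limited Hamilton--Jacobi equations \cite{IM,Sic} do not apply, see also \cite{CFGM}. Finally, conservation laws on networks admit many inequivalent vertex conditions, see \cite{ACD,CGP,MFR}, and it is not clear beforehand that the particles select one. A microscopic derivation at a bifurcation has been given in \cite{CF}, but for a follow--the--leader model, whose limit is of Hamilton--Jacobi type.

Here we prove the hydrodynamic limit on every finite network and for every choice of the rates at the vertices, see Theorem \ref{main}. To each vertex is attached a map $\Gamma$, which turns the largest currents that the incident arcs could sustain into the currents that actually pass. The same map gives the limit of the stationary currents in a large open junction, see Theorem \ref{stat}. For totally asymmetric lanes merging into one we compute $\Gamma$, and find Daganzo's merge rule \cite{Dag} with equal priorities. In general $\Gamma$ is defined by a limit, which is already the case for a slow bond, see \cite{BSS}. We give no rate of convergence.

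Our uniqueness proof adapts the arc by arc structure of the numerical scheme of Carlini and Siconolfi \cite{CS}. There every arc evolves by itself and proposes a value at its endpoints, and the network only intervenes through a correction of these values by the flux limiter. The correction is analyzed by following optimal trajectories backward and by bounding from below the action of closed curves. We use two similar devices to reduce our problem to a finite dimensional one at each vertex, see Sections \ref{arc} and \ref{vertex}. Related uses of the Lax formula at a boundary or at a road junction can be found in \cite{BN,HPS,Jin,LeF}.

What replaces the scalar flux limiter of \cite{CS} is not given in advance. We define it through the set of all states that the junction can sustain for a long time, at whatever scale. The traces of any limit point belong to this set, because at almost every time they can be predicted from the past. The delicate point is to compare two states sustained at unrelated scales, which is done in Section \ref{dissi} by passing through a stationary measure. The coupling inequalities used there go back to \cite{Rez} and, near a boundary, to \cite{Ba04,Ba12}. The notion of dissipative set is that of \cite{AKR}, extended to networks in \cite{ACD,MFR}. That an $L^1$ contraction should force a vertex condition of this type is the theme of \cite{Card}, for two arcs.

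\subsection{Organization of the paper}
Section \ref{defs} introduces the particle system and the limit problem. Sections \ref{arc} and \ref{vertex} are deterministic, and lead to a uniqueness result. In Sections \ref{asym} and \ref{sust} we study the limit points of the particle system, first on the arcs and then at the vertices, and in Section \ref{dissi} we prove the dissipation inequality. The main theorem is in Section \ref{mainsec}, stationary currents and examples are in Section \ref{examples}. The appendix records the facts on the exclusion process in $\Z$ that we use.

\subsection{Notations}
We write $a\wedge b$, $a\vee b$ for the minimum and the maximum, $a^+=a\vee0$, and $\sgn 0=0$. The integral of $F$ with respect to $\mu$ is $\mu(F)$. A function of a particle configuration is {\it local} if it depends on finitely many sites. The Bernoulli product measure of density $a$ is $\nu_a$.

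\subsection{Networks}
A {\it network} consists of a finite set $\VV$ of vertices and a finite set $\EE$ of oriented arcs. An arc $\ga$ is a copy of an interval $[0,|\ga|]$, with $|\ga|>0$. It has an {\it outgoing end} at $0$ and an {\it incoming end} at $|\ga|$, each attached to a vertex. Multiple arcs and self--loops are allowed. We denote by $\EE_x$ the set of ends attached to $x\in\VV$.

\section{Basic definitions and assumptions}\label{defs}

\subsection{The particle system}
Given a large integer $n$, an arc $\ga$ carries the sites $0,\dots,n_\ga=\lfloor n|\ga|\rfloor$, each holding at most one particle. A particle jumps to the next site at rate $p_\ga$ and to the previous one at rate $q_\ga$, provided the target is empty. We assume $p_\ga>q_\ga\ge0$ and set
\[ r_\ga=p_\ga-q_\ga,\qquad f_\ga(a)=r_\ga\,a(1-a),\qquad c_\ga=r_\ga/4 .\]

A vertex $x$ carries a {\it junction} $J_x$. This is a finite set, made of the extreme sites of the ends in $\EE_x$, which are distinct, and possibly of further sites. Particles jump between the sites of $J_x$, under the exclusion rule, at arbitrary nonnegative rates. Each site of $J_x$ is also filled and emptied at arbitrary nonnegative rates; if these vanish the junction is {\it conservative}. No rate depends on $n$.

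Every possible move is triggered by its own Poisson clock, and two processes using the same clocks are said to be {\it coupled}. A site where they differ is a {\it discrepancy}. We will use two elementary facts, in which $\Lambda=2\max_\ga(p_\ga+q_\ga)$.
\begin{itemize}
\item[{\bf (C1)}] A ring of a clock does not increase the number of discrepancies at the sites involved.
\item[{\bf (C2)}] The probability that discrepancies advance by more than $\Lambda T$ sites along an arc within time $T$ tends to $0$ as $T\to\infty$.
\end{itemize}
The first holds because a jump replaces two occupation numbers by their minimum and maximum. The second holds because each advance needs a ring at the next bond.

We denote by $\eta_t$ the configuration at time $t$, and by
\[\pi^n_\ga(t)=\frac1n\sum_{i=0}^{n_\ga}\eta_{nt}(\ga,i)\,\delta_{i/n}\]
the empirical measure of $\ga$. Our only assumption on the initial state is:
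\begin{itemize}
\item[{\bf (H)}] there are measurable functions $\rho^0_\ga:[0,|\ga|]\to[0,1]$ such that $\pi^n_\ga(0)\to\rho^0_\ga\,ds$ weakly, in probability, for every $\ga$.
\end{itemize}

\subsection{Variables of an end}
Let $k$ be an end of $\ga$. We write $p_k,q_k,r_k,f_k,c_k$ for the data of $\ga$. Points $y\in[0,|\ga|]$ and sites $i=0,\dots,n_\ga$ are now counted {\it from the vertex}. If $k$ is incoming, $\eta_k(i)$ and $\rho_k$ stand for the occupation number and the density of particles. If $k$ is outgoing, they stand for those of {\it holes}. In both cases the objects we count jump toward the vertex at rate $p_k$ and away from it at rate $q_k$, and the equation $\partial_t\rho_\ga+\partial_sf_\ga(\rho_\ga)=0$ becomes
\begin{equation}\label{burgers}
\partial_t\rho_k-\partial_yf_k(\rho_k)=0 .
\end{equation}
The bond $i\ge1$ joins the sites $i$ and $i-1$. We denote by $C_{k,i}(t)$ the net number of jumps across it toward the vertex up to time $t$. Its compensator is the time integral of
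\[ w_{k,i}=p_k\,\eta_k(i)\big(1-\eta_k(i-1)\big)-q_k\,\eta_k(i-1)\big(1-\eta_k(i)\big).\]
The {\it star process} at $x$ is the system formed by $J_x$ and by one infinite arm, with sites $i\ge1$, for each $k\in\EE_x$.

For $j\in[0,c_k]$ we denote by $\rho_k^-(j)\le\frac12\le\rho_k^+(j)$ the solutions of $f_k(a)=j$. We further set
\[\hat f_k(a)=f_k\big(a\wedge\tfrac12\big),\qquad \Phi_k(a,b)=\sgn(a-b)\big(f_k(a)-f_k(b)\big).\]

\subsection{The limit problem}
Assume that a set $\GG_x\subset[0,1]^{\EE_x}$ is given for each vertex.

\begin{Definition}\label{defsol}
A {\it solution of} (CL) is a family of functions $\rho_\ga\in C([0,\infty);L^1(0,|\ga|))$, with values in $[0,1]$ and $\rho_\ga(0)=\rho^0_\ga$, such that
\begin{itemize}
\item[{\bf (i)}] $\rho_\ga$ is an entropy solution of $\partial_t\rho+\partial_sf_\ga(\rho)=0$ in $(0,\infty)\times(0,|\ga|)$, for any $\ga$;
\item[{\bf (ii)}] $\big(\rho_k(t,0+)\big)_{k\in\EE_x}\in\GG_x$ for any $x$ and a.e. $t$.
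\end{itemize}
\end{Definition}

The traces in {\bf (ii)} exist by Proposition \ref{trace} below.

\begin{Definition}
The set $\GG_x$ is {\it dissipative} if
\[\sum_{k\in\EE_x}\Phi_k(\rho_k,\wtd\rho_k)\ge0\qquad\hbox{for any $\rho$, $\wtd\rho$ in $\GG_x$.}\]
\end{Definition}

\section{The local problem on an arc}\label{arc}

We fix an end of an arc $\ga$ and omit its index. We define
\[G(t,z)=\max_{a\in[0,1]}\{t\,f(a)+a\,z\}\qquad\hbox{for $t\ge0$, $z\in\R$.}\]
This function is convex and positively homogeneous, hence subadditive. For $t>0$ it is of class $C^1$, with
\[G_z=A(z/t),\qquad G_t=f(A(z/t)),\qquad A(v)=0\vee\Big(\frac12+\frac v{2r}\Big)\wedge1 .\]
Moreover $G(t,z)=z$ for $z\ge rt$, $G(t,z)=0$ for $z\le-rt$, and
\begin{equation}\label{Gbound}
G(t,z)\ge c\,t+z/2,\qquad G(t,0)=c\,t .
\end{equation}

A weak solution $\rho$ of \eqref{burgers} with values in $[0,1]$ has a Lipschitz {\it potential} $U$, defined by $U_y=\rho$, $U_t=f(\rho)$, $U(0,0)=0$. We use the following classical consequence of the Lax--Oleinik formula and of the finite speed of propagation, see \cite{Evans,Kru}. A Lipschitz function $U$, with $0\le U_y\le1$ and $U(0,0)=0$, is the potential of an entropy solution continuous in time with values in $L^1$ if and only if
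\begin{equation}\label{HL}
U(t,y)=\min_{|z|\le rh}\{U(t-h,y-z)+G(h,z)\}
\end{equation}
whenever $0<h\le t$ and $\Lambda h<y\wedge(|\ga|-y)$.

Throughout the section $U$ is such a potential. We set $\tau=\min_{\ga\in\EE}|\ga|/(4r_\ga)$ and
\[N(t)=U(t,0),\qquad D(t)=\min_{y'\in[0,|\ga|]}\{U(0,y')+G(t,-y')\}.\]
Thus $N$ is the mass which has crossed the end, and $0\le\dot N\le c$. The function $D$ is the value proposed by the arc, and it depends only on the initial datum.

\begin{Lemma}\label{lax}
For $0\le s\le t$ and $y$, $y'$ in $[0,|\ga|]$ we have
\begin{equation}\label{subopt}
U(t,y)\le U(s,y')+G(t-s,y-y').
\end{equation}
If $0<t\le\tau$ and $y\le|\ga|/2$, equality holds at some point $(s,y')$ with $s=0$ or $y'=0$, which we call a {\rm source} of $(t,y)$.
\end{Lemma}

\begin{proof}
For any $v$ we have $U_t+vU_y=f(\rho)+v\rho\le G(1,v)$ a.e. Integrating along almost every line of slope $v$, and using continuity, we get \eqref{subopt}.

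We then go backward from $(t,y)$. The points $(s,y')$ with $|y-y'|\le r(t-s)$ where equality holds form a compact set containing $(t,y)$. Take one with minimal $s$, and note that $y'\le\frac34|\ga|$. If $s$ and $y'$ were both positive, \eqref{HL} at $(s,y')$ and the subadditivity of $G$ would give a point of the set with a smaller time.
\end{proof}

In particular $N\le D$, and $U$ is determined in $[0,\tau]\times[0,|\ga|/2]$ by $U(0,\cdot)$ and $N$. From $\dot N\le c$ and \eqref{Gbound} we also get
\begin{equation}\label{loop}
N(t-h)+G(h,y)\ge N(t)+y/2\qquad\hbox{for $0\le h\le t$.}
\end{equation}
For $y=0$ this says that nothing is gained by a trajectory which starts from the vertex and returns to it. It plays the role of the estimate on closed curves in \cite[Section 8]{CS}.

\begin{Proposition}\label{trace}
Let $N$ be differentiable at $t\in(0,\tau)$. Then the essential limit $\rho(t,0+)$ exists, and
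\[\rho(t,0+)=\begin{cases}\rho^-(\dot N(t))&\hbox{if $N(t)=D(t)$,}\\ \rho^+(\dot N(t))&\hbox{if $N(t)<D(t)$.}\end{cases}\]
\end{Proposition}

\begin{proof}
Set $j=\dot N(t)$, and let $y_m\to0^+$ be differentiability points of $U(t,\cdot)$. If $(s,y')$ is a source of $(t,y_m)$, the right hand side of \eqref{subopt} touches $U(t,\cdot)$ from above at $y_m$, so that $U_y(t,y_m)=G_z(t-s,y_m-y')$. Up to subsequences there are two cases.

In the first case the sources are $(0,y_m')$, with $y'_m\to y'$. Then
\begin{equation}\label{touch}
N(t)=U(0,y')+G(t,-y'),
\end{equation}
and so $N(t)=D(t)$. By \eqref{subopt}, the function $U(0,y')+G(\cdot,-y')$ touches $N$ from above at $t$. Hence $j=f(A(-y'/t))$, with $A(-y'/t)\le\frac12$, which yields
\[U_y(t,y_m)\to A(-y'/t)=\rho^-(j).\]

In the second case the sources are $(t-h_m,0)$. We can take $h_m\ge y_m/r$, since $N$ is nondecreasing and $G(h,y_m)=y_m$ for $h\le y_m/r$. We can also assume $h_m\to h$ and $y_m/h_m\to v\in[0,r]$, so that $U_y(t,y_m)\to A(v)\ge\frac12$. If $h>0$, then $v=0$ and $N(t)=N(t-h)+ch$, which forces $j=c=f(A(v))$. If $h=0$, we have for any $\lambda>0$ and $m$ large
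\[N(t-h_m)+G(h_m,y_m)\le N(t-\lambda h_m)+G(\lambda h_m,y_m).\]
We subtract $N(t)$, divide by $h_m$ and pass to the limit. We find that $\lambda=1$ minimizes $G(\lambda,v)-\lambda j$, and again $j=f(A(v))$. Therefore $U_y(t,y_m)\to\rho^+(j)$.

If $N(t)<D(t)$ only the second case occurs, and if $j=c$ the two limits agree. Assume finally $N(t)=D(t)$ and $j<c$. Any $y'$ optimal for $D(t)$ satisfies \eqref{touch}, whence $A(-y'/t)=\rho^-(j)<\frac12$ and, by \eqref{subopt},
\[U(t,y)\le N(t)+\rho^-(j)\,y+o(y).\]
In view of \eqref{loop}, the second case cannot occur.
\end{proof}

By restarting at later times we see that $\rho(t,0+)$ exists, with $f(\rho(t,0+))=\dot N(t)$, for a.e. $t>0$.

\section{The problem at a vertex}\label{vertex}

Let $x$ be a vertex, and let continuous functions $D_k$, $k\in\EE_x$, be given on $[0,\tau]$.

\begin{Definition}\label{defV}
A family $N=(N_k)_{k\in\EE_x}$ of Lipschitz functions on $[0,\tau]$ {\it solves} (V) if
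\[N_k(0)=0,\qquad 0\le\dot N_k\le c_k,\qquad N_k\le D_k,\]
and if, for a.e. $t$, the set $\GG_x$ contains the vector $\rho(t)$ with components $\rho_k^-(\dot N_k(t))$ when $N_k(t)=D_k(t)$, and $\rho_k^+(\dot N_k(t))$ otherwise.
\end{Definition}

\begin{Lemma}\label{uniV}
If $\GG_x$ is dissipative, then {\rm (V)} has at most one solution.
\end{Lemma}

\begin{proof}
Let $N$, $\wtd N$ be solutions, with vectors $\rho$, $\wtd\rho$. We claim that a.e.
\[\frac d{dt}|N_k-\wtd N_k|\le-\Phi_k(\rho_k,\wtd\rho_k).\]
Almost everywhere in the set where $N_k=\wtd N_k$ we have $f_k(\rho_k)=f_k(\wtd\rho_k)$, and both sides vanish. Where $N_k>\wtd N_k$, the left hand side is $f_k(\rho_k)-f_k(\wtd\rho_k)$, and $\wtd\rho_k\ge\frac12$ because $\wtd N_k<D_k$. If $\rho_k\le\wtd\rho_k$ the claim is an equality. If $\rho_k>\wtd\rho_k$ the left hand side is negative and the right hand side positive. The remaining case is symmetric.

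Summing over $k$, we see that $\sum_k|N_k-\wtd N_k|$ is nonincreasing, and hence null.
\end{proof}

\begin{Proposition}\label{uni}
If all the $\GG_x$ are dissipative, then {\rm (CL)} has at most one solution.
\end{Proposition}

\begin{proof}
By Proposition \ref{trace}, the functions $N_k$ of a solution solve (V) at each vertex, with $D_k$ determined by the initial datum. They are therefore unique in $[0,\tau]$. Any point of an arc $\ga$ is within distance $|\ga|/2$ of one of its ends, so the solution is unique in $[0,\tau]$ by Lemma \ref{lax}. We conclude by iteration.
\end{proof}

\section{Asymptotic analysis}\label{asym}

We assume {\bf (H)}. For an end $k$ of $\ga$ and $1\le i\le n_\ga$ we define
\[U^n_k(t,i/n)=\frac1n\Big(C_{k,1}(nt)+\sum_{l=1}^{i-1}\eta_{k,nt}(l)\Big).\]
We interpolate linearly in $y$, and extend by constants to $[0,|\ga|]$. Conservation of mass gives
\begin{equation}\label{incr}
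U^n_k(t,i/n)-U^n_k(0,i/n)=C_{k,i}(nt)/n .
\end{equation}
The slopes of $U^n_k(t,\cdot)$ lie in $[0,1]$. By \eqref{incr}, the time increments at a given bond are bounded by those of a rescaled Poisson process of rate $p_k+q_k$. The laws of $U^n=(U_k^n)_k$ are thus tight in the Skorokhod space, and any limit point $U$ is almost surely Lipschitz continuous, with $0\le\partial_yU_k\le1$ and $U_k(0,y)=\int_0^y\rho^0_k$. The two ends of an arc define the same density $\rho_\ga$. At this stage $U$ may be random.

\begin{Proposition}\label{arcs}
Almost surely, any limit point satisfies item {\bf (i)} of Definition \ref{defsol}, and the $U_k$ are its potentials.
\end{Proposition}

\begin{proof}
Fix $k$, and $t$, $h$, $y$ as in \eqref{HL}. At time $n(t-h)$ we copy the sites $1,\dots,n_\ga-1$ into an otherwise empty line $\Z$, where we run the exclusion process, coupled with ours on the common bonds. By {\bf (C2)}, with probability tending to $1$ the two processes have the same current across the bond $\lceil ny\rceil$ up to time $nt$. The Markov property, \eqref{incr} and Corollary \ref{uniform} then give
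\[U^n_k(t,y)-\min_{|z|\le r_kh}\{U^n_k(t-h,y-z)+G(h,z)\}\to0\]
in probability. Hence $U_k$ satisfies \eqref{HL} almost surely for all rational $t$, $h$, $y$, and then for all values by continuity.
\end{proof}

\section{Solution property at the vertices}\label{sust}

We now choose the sets $\GG_x$. Given an initial law $\mu$ for the star process at $x$, an integer $\ell\ge1$ and $T>0$, we define the vector $R(\mu,\ell,T)$ with components
\[R_k(\mu,\ell,T)=\frac1{\ell T}\sum_{i=1}^\ell\int_0^T\Ex_\mu\big[\big(\eta_{k,t}(i),\,w_{k,i}(\eta_t)\big)\big]\,dt\in\R^2,\qquad k\in\EE_x .\]
It records the mean density and the mean current in each arm.

\begin{Definition}\label{defG}
A vector $\rho\in[0,1]^{\EE_x}$ belongs to $\GG_x$ if there is a sequence $(\mu_m,\ell_m,T_m)$, which we say {\it sustains} $\rho$, such that
\[\ell_m\to\infty,\qquad \ell_m/T_m\to0,\qquad R_k(\mu_m,\ell_m,T_m)\to(\rho_k,f_k(\rho_k))\quad\hbox{for any $k$.}\]
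\end{Definition}

From now on $\GG_x$ denotes this set. It depends only on the star process at $x$.

\begin{Proposition}\label{vertices}
Almost surely, any limit point satisfies item {\bf (ii)} of Definition \ref{defsol}.
\end{Proposition}

\begin{proof}
Let $\AA_\eps$ be the closure of the set of vectors $R(\mu,\ell,T)$ with $\ell\ge1/\eps$ and $\ell/T\le\eps$. We set
\[Z(t)=\big(\rho_k(t,0+),\,f_k(\rho_k(t,0+))\big)_{k\in\EE_x}.\]
It is enough to show, for any fixed $\eps>0$, that almost surely $Z(t)\in\AA_\eps$ for a.e. $t$.

Take $\theta$, $\delta$ positive with $\theta\le\eps\delta$ and $\theta+\Lambda\delta<\min_\ga|\ga|/2$. Let $X(t)$ be the vector with components
\[\frac1{\theta\delta}\Big(\int_t^{t+\delta}\big(U_k(s,\theta)-U_k(s,0)\big)ds,\ \int_0^\theta\big(U_k(t+\delta,y)-U_k(t,y)\big)dy\Big),\]
and define $X^n(t)$ in the same way from $U^n$. For fixed $t$, $\theta$, $\delta$, the $X^n(t)$ are bounded in $L^2$. Up to an error vanishing in $L^1$, their components are the averages of $\eta_k(i)$ and of the current across the bond $i$, for $1\le i\le\lfloor n\theta\rfloor$, during the time interval $[nt,nt+n\delta]$.

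At time $nt$ we copy into a star process the junction $J_x$ and the half of each arc adjacent to it. By {\bf (C2)} the two coupled processes agree in the above window with probability tending to $1$. Denoting by $\mathcal F_t^n$ the past up to time $nt$, we infer from the Markov property that
\[\Ex\,\dist\big(\Ex[X^n(t)\mid\mathcal F^n_t],\AA_\eps\big)\to0 .\]
For $t\ge\delta$ the vector $X^n(t-\delta)$ is $\mathcal F^n_t$--measurable. Jensen's inequality therefore yields
\[\Ex\,\dist(X^n(t-\delta),\AA_\eps)\le\Ex\,|X^n(t)-X^n(t-\delta)|+o(1),\]
and the same inequality holds for $X$, without the error term.

We proceed by letting $\theta\to0$. By Propositions \ref{arcs} and \ref{trace}, $X(t)$ converges boundedly to $Z^\delta(t)=\delta^{-1}\int_t^{t+\delta}Z$. Consequently, for $\delta\le t_1<t_2$,
\[\Ex\int_{t_1}^{t_2}\dist(Z^\delta(t-\delta),\AA_\eps)\,dt\le\Ex\int_{t_1}^{t_2}|Z^\delta(t)-Z^\delta(t-\delta)|\,dt .\]
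As $\delta\to0$, both $Z^\delta(t)$ and $Z^\delta(t-\delta)$ converge boundedly to $Z(t)$ for a.e. $t$. Thus $\Ex\int_{t_1}^{t_2}\dist(Z,\AA_\eps)\,dt=0$.
\end{proof}

\section{Dissipation at the vertices}\label{dissi}

This section is devoted to the following result.

\begin{Theorem}\label{diss}
The set $\GG_x$ is dissipative.
\end{Theorem}

\subsection{The flux of discrepancies}
We fix an arm and omit its index. Given two configurations $\eta$, $\zeta$, we set $\Delta_i=|\eta(i)-\zeta(i)|$ and
\[\phi_i=\begin{cases}w_i(\eta)-w_i(\zeta)&\hbox{if $\eta\ge\zeta$ at both sites $i$, $i-1$,}\\ w_i(\zeta)-w_i(\eta)&\hbox{if $\eta\le\zeta$ at both sites $i$, $i-1$,}\\0&\hbox{otherwise.}\end{cases}\]
Let $\LL$ be the generator of two coupled processes on $\Z$, and $\LL_i$ the part due to the bond $i$. Then
\begin{equation}\label{bond}
\LL_i\Delta_i\le-\phi_i,\qquad\LL_i\Delta_{i-1}\le\phi_i .
\end{equation}
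Indeed, in the first two cases the order is preserved and equality holds. In the third case any ring removes both discrepancies. For a weight $g\ge0$, the bond $i$ thus contributes at most $(g(i-1)-g(i))\,\phi_i$ to the drift of $\sum_l g(l)\Delta_l$. We will use the weights
\[g_\ell(i)=(1-i/\ell)^+ .\]

Let $\pi$ be a law on configurations, or on pairs of configurations, of the sites $i\ge0$. We extend them by $0$ to $\Z$, and denote by $[\pi]_\ell$ the average of the translates of $\pi$ which bring the sites $1,\dots,\ell$ to the origin. For instance $[\pi]_\ell(\phi_0)=\ell^{-1}\sum_{i=1}^\ell\pi(\phi_i)$.

We say that a sequence $\pi_m$ is {\it almost stationary} if there are $\eps_m\to0$ such that
\[|\pi_m(\LL F)|\le\eps_m\|F\|_\infty\]
for any local $F$ depending only on sites $i\ge1$. This holds, with $\eps_m=2/T_m$, for the time average over $[0,T_m]$ of the law of two processes coupled on the bonds $i\ge1$, provided $T_m\to\infty$. It also holds, with $\eps_m=0$, for the constant sequence given by a weak limit of such averages.

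\begin{Lemma}\label{aver}
Let $\pi_m$ be almost stationary, $\ell_m\to\infty$ and $\bar\pi_m=[\pi_m]_{\ell_m}$. Assume that
\[\bar\pi_m(\eta(0))\to a,\qquad\bar\pi_m(w_0(\eta))\to f(a),\]
and that the second marginals of $\bar\pi_m$ converge to $\int\nu_b\,\kappa(db)$. Then
\[\bar\pi_m(\phi_0)\to\int\Phi(a,b)\,\kappa(db).\]
\end{Lemma}

\begin{proof}
Any weak limit point $\bar\pi$ is translation invariant and satisfies $\bar\pi(\LL F)=0$ for all local $F$, so it is stationary. By Theorem \ref{liggett} its first marginal is a mixture $\int\nu_b\,\kappa'(db)$. The assumptions give $\int b\,d\kappa'=a$ and $\int f\,d\kappa'=f(a)$, and the strict concavity of $f$ forces $\kappa'=\delta_a$.

By the same theorem, $\bar\pi$ is carried by the translation invariant events $\{\eta\le\zeta\}$ and $\{\eta\ge\zeta\}$. On each of them $\phi_0=\pm(w_0(\zeta)-w_0(\eta))$, and by the ergodic theorem we can replace $w_0$ by its spatial average when integrating. This average is $f(a)$ for $\eta$ and $f(b)$ for $\zeta$, where the density $b$ of $\zeta$ has law $\kappa$. Since $a\le b$ on the first event and $a\ge b$ on the second, we get $\bar\pi(\phi_0)=\int\Phi(a,b)\,\kappa(db)$.
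\end{proof}

\subsection{Comparison with a stationary measure}
Let $\mu$ be stationary for the star process, with marginal $\mu_k$ on the arm $k$, and let $\ell_m\to\infty$. The limit points of $[\mu_k]_{\ell_m}$ are translation invariant and stationary on $\Z$. By Theorem \ref{liggett} we thus have, along a subsequence,
\[[\mu_k]_{\ell_m}\to\int\nu_b\,\kappa_k(db)\qquad\hbox{for any $k\in\EE_x$.}\]
We call any family $(\kappa_k)$ obtained in this way a {\it profile} of $\mu$.

\begin{Lemma}\label{kato}
If $\rho\in\GG_x$, then any stationary measure $\mu$ has a profile such that
\[\sum_{k\in\EE_x}\int\Phi_k(\rho_k,b)\,\kappa_k(db)\ge0 .\]
\end{Lemma}

\begin{proof}
Let $(\mu_m,\ell_m,T_m)$ sustain $\rho$. Up to a subsequence, $\mu$ has a profile along $\ell_m$. We couple the star processes started from $\mu_m$ and from $\mu$, and denote by $\pi_{m,k}$ the time average over $[0,T_m]$ of their joint law on the arm $k$.

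We count the discrepancies with weight $1$ in $J_x$ and with weight $g_{\ell_m}$ on the arms. This count lies between $0$ and $\#J_x+\ell_m\,\#\EE_x$, and the clocks of the junction do not increase it by {\bf (C1)}. Dynkin's formula and \eqref{bond} give
\[\sum_k\,[\pi_{m,k}]_{\ell_m}(\phi_0)\ge-\frac{\#J_x+\ell_m\,\#\EE_x}{T_m}.\]
We pass to the limit by Lemma \ref{aver}.
\end{proof}

\begin{Lemma}\label{layer}
If $\wtd\rho\in\GG_x$, there is a stationary measure $\mu$ all of whose profiles satisfy
\[\int\Phi_k(a,b)\,\kappa_k(db)\le\Phi_k(a,\wtd\rho_k)\qquad\hbox{for any $k\in\EE_x$, $a\in[0,1]$.}\]
\end{Lemma}

\begin{proof}
Let $(\mu_m,\ell_m,T_m)$ sustain $\wtd\rho$. Up to a subsequence, the time averages over $[0,T_m]$ of the law of the star process started from $\mu_m$ converge to a stationary measure $\mu$.

Fix $k$ and $a$. We run a process $\xi$ on $\Z$ with stationary law $\nu_a$, coupled with the arm $k$ on the bonds $i\ge1$. Let $\pi_m$ be the time average over $[0,T_m]$ of the joint law of $\xi$ and the arm. Along a further subsequence $\pi_m\to\pi$, where $\pi$ has marginals $\nu_a$ and $\mu_k$.

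For $\ell\le\ell_m$ the weight $g_{\ell_m}-g_\ell$ is nonnegative and vanishes at $i=0$, so the junction does not affect the corresponding count of discrepancies. We obtain from \eqref{bond}
\[[\pi_m]_\ell(\phi_0)\le[\pi_m]_{\ell_m}(\phi_0)+\ell_m/T_m .\]
We let $m\to\infty$ with $\ell$ fixed, and apply Lemma \ref{aver} to the right hand side, with the arm as first component. Since $\phi_0$ and $\Phi_k$ are symmetric, we find
\[[\pi]_\ell(\phi_0)\le\Phi_k(a,\wtd\rho_k)\qquad\hbox{for any $\ell$.}\]
We finally let $\ell\to\infty$ along a sequence defining the given profile. Lemma \ref{aver}, now with $\xi$ as first component, gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diss}]
Given $\rho$, $\wtd\rho$ in $\GG_x$, we apply Lemma \ref{kato} to $\rho$ and to the measure $\mu$ that Lemma \ref{layer} associates with $\wtd\rho$. Taking $a=\rho_k$ on the arm $k$, we get
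\[0\le\sum_k\int\Phi_k(\rho_k,b)\,\kappa_k(db)\le\sum_k\Phi_k(\rho_k,\wtd\rho_k).\qedhere\]
\end{proof}

\section{Main convergence theorem}\label{mainsec}

\begin{Theorem}\label{main}
For any finite network and any choice of the junctions, the following holds.
\begin{itemize}
\item[{\bf (i)}] For any measurable datum $\rho^0$ with values in $[0,1]$, problem {\rm (CL)} has one and only one solution $\rho$. The map $\rho^0\mapsto\rho(t)$ is nonexpansive in $L^1$ of the network.
\item[{\bf (ii)}] Under {\bf (H)}, for any arc $\ga$, continuous function $\varphi$ and $T>0$,
\[\sup_{t\le T}\Big|\pi^n_\ga(t)(\varphi)-\int_0^{|\ga|}\varphi(s)\,\rho_\ga(t,s)\,ds\Big|\to0\qquad\hbox{in probability.}\]
\item[{\bf (iii)}] Let $x$ be a vertex and $d\in\prod_{k\in\EE_x}[0,c_k]$. Start the star process with Bernoulli law of density $\rho_k^-(d_k)$ on each arm. Then the limits
\[\Gamma_k(d)=\lim_{T\to\infty}C_{k,1}(T)/T\]
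exist in probability and are deterministic. They satisfy $0\le\Gamma_k(d)\le d_k$ and
\[\sum_k|\Gamma_k(d)-\Gamma_k(d')|\le2\sum_k|d_k-d'_k| .\]
\item[{\bf (iv)}] A vector $\rho\in[0,1]^{\EE_x}$ belongs to $\GG_x$ if and only if
\[f_k(\rho_k)=\Gamma_k\big((\hat f_l(\rho_l))_{l\in\EE_x}\big)\qquad\hbox{for any $k\in\EE_x$.}\]
\end{itemize}
\end{Theorem}

\begin{proof}
By Propositions \ref{arcs} and \ref{vertices}, any limit point of $U^n$ is almost surely the family of potentials of a solution of (CL). This solution is unique by Theorem \ref{diss} and Proposition \ref{uni}. Hence the whole sequence converges in probability, locally uniformly, which gives {\bf (ii)}.

Any datum satisfies {\bf (H)} for the product measures given by its averages on cells of length $1/n$, and existence follows. Two data can be coupled, site by site, so that the expected number of discrepancies is at most $n\|\rho^0-\wtd\rho^{\,0}\|_{L^1}+O(1)$. By {\bf (C1)} and the weak lower semicontinuity of the norm, we get the rest of {\bf (i)}.

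To prove {\bf (iii)}, we take a datum equal to $\rho_k^-(d_k)$ on the half of the arc adjacent to each $k\in\EE_x$. Then $D_k(t)=d_k\,t$ in $[0,\tau]$, and the solution of (CL) provides a solution $N$ of (V). For $0<\lambda<1$ the function $t\mapsto N(\lambda t)/\lambda$ also solves (V), so $N$ is linear by Lemma \ref{uniV}. We write $N(t)=t\,\Gamma(d)$, and $0\le\Gamma_k(d)\le d_k$. For small $t>0$, {\bf (C2)} and the convergence of $U^n_k(t,0)$ show that $C_{k,1}(nt)/(nt)\to\Gamma_k(d)$ for the star process. The intermediate times are controlled by the Poisson clocks.

By Definition \ref{defV}, the set $\GG_x$ contains the vector $\bar\rho(d)$ given by
\begin{equation}\label{rbar}
\bar\rho_k(d)=\begin{cases}\rho^-_k(d_k)\le\frac12&\hbox{if $\Gamma_k(d)=d_k$,}\\ \rho_k^+(\Gamma_k(d))>\frac12&\hbox{if $\Gamma_k(d)<d_k$.}\end{cases}
\end{equation}
Setting $j=\Gamma(d)$ and $j'=\Gamma(d')$, we claim that
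\[\Phi_k(\bar\rho_k(d),\bar\rho_k(d'))+|j_k-j_k'|\le2|d_k-d_k'| .\]
The left hand side equals $2|d_k-d_k'|$ if both densities are in the first case of \eqref{rbar}, and $0$ if both are in the second. If, say, only $\bar\rho_k(d)$ is in the first case, it equals $2(j_k'-d_k)^+\le2(d_k'-d_k)^+$. Summing over $k$ and using Theorem \ref{diss}, we complete the proof of {\bf (iii)}.

Finally, given $\rho$, we set $d_k=\hat f_k(\rho_k)$, so that $f_k(\rho_k)=d_k$ exactly when $\rho_k\le\frac12$. If $\rho\in\GG_x$, then $N_k(t)=t\,f_k(\rho_k)$ solves (V) with $D_k(t)=d_k\,t$, and $f_k(\rho_k)=\Gamma_k(d)$ by uniqueness. Conversely, these equalities imply $\rho=\bar\rho(d)\in\GG_x$. This proves {\bf (iv)}.
\end{proof}

\section{Stationary currents and examples}\label{examples}

\subsection{Open junctions}
We cut each arm of the star process at the site $n$ and attach to it a reservoir of density $\alpha_k\in[0,1]$. Namely, $\eta_k(n)$ is set to $1$ at rate $p_k\alpha_k$ and to $0$ at rate $q_k(1-\alpha_k)$. Let $\mu^n$ be any stationary law of this finite system. The mean current $j^n_k=\mu^n(w_{k,i})$ does not depend on $i\in\{1,\dots,n\}$.

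\begin{Theorem}\label{stat}
We have $j^n_k\to\Gamma_k(d)$ for any $k$, where $d_k=\hat f_k(\alpha_k)$.
\end{Theorem}

\begin{proof}
Along a subsequence, $\mu^n$ converges to a stationary measure $\mu$ of the star process, and $j^n_k\to j_k$. Let $(\kappa_k)$ be the profile of $\mu$ given by Lemma \ref{kato} for $\bar\rho=\bar\rho(d)$. Then $j_k=\int f_k\,d\kappa_k$. It is enough to prove that
\begin{equation}\label{goal}
\int\Phi_k(\bar\rho_k,b)\,\kappa_k(db)\le-|j_k-\Gamma_k(d)|\qquad\hbox{for any $k$.}
\end{equation}

We fix $k$, omit it, and set $a=\alpha\wedge\frac12$. Let $\xi$ be the process on $\{i\in\Z\mid i\le n\}$ with a reservoir of density $a$ at $n$, in its stationary law $\nu_a$. We couple it with the arm on the bonds $i\ge1$. At the reservoir, the excess of the filling rate acts on $\eta$ only, and the excess of the emptying rate on $\xi$ only. Thus the reservoir never increases $(\xi(n)-\eta(n))^+$, nor $|\xi(n)-\eta(n)|$ if $a=\alpha$.

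By averaging in time we get a stationary joint law $\pi^n$ of $\xi$ and the arm. Up to a subsequence $\pi^n\to\pi$, where $\pi$ has marginals $\nu_a$ and $\mu_k$, and is almost stationary as a constant sequence. Since $2(\xi(i)-\eta(i))^+=\Delta_i+\xi(i)-\eta(i)$, these quantities satisfy \eqref{bond} with $\phi_i+w_i(\xi)-w_i(\eta)$ in place of $\phi_i$. Using the weight $1-g_\ell$ and stationarity, and letting $n\to\infty$, we find for any $\ell$
\[[\pi]_\ell\big(\phi_0+w_0(\xi)-w_0(\eta)\big)\le0,\qquad\hbox{and}\quad[\pi]_\ell(\phi_0)\le0\ \hbox{ if $a=\alpha$.}\]
By Lemma \ref{aver}, the first inequality gives $\int_{b<a}(f(a)-f(b))\,\kappa(db)\le0$. As $a\le\frac12$, the measure $\kappa$ is carried by $[a,1]$.

If $\bar\rho\ge\frac12$, then $f\ge f(\bar\rho)=\Gamma(d)$ in $[a,\bar\rho]$. Hence $\Phi(\bar\rho,b)=-|f(b)-\Gamma(d)|$ for any $b\ge a$, and \eqref{goal} follows from Jensen's inequality. If $\bar\rho<\frac12$, then $\bar\rho=a=\alpha$ by \eqref{rbar}. The integral in \eqref{goal} now equals $j-\Gamma(d)$, and it is nonpositive by the second inequality and Lemma \ref{aver}.
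\end{proof}

\subsection{Vertices of degree two}
At a conservative junction the number of particles in $J_x$ is bounded. By item {\bf (iii)} of Theorem \ref{main}, the sum of the $\Gamma_k$ over the incoming ends therefore equals the sum over the outgoing ones.

Assume that there is one end of each type, and let $j=\Gamma_1(d)=\Gamma_2(d)$. Then
\[j=d_1\wedge d_2\wedge\bar c,\qquad\hbox{where $\bar c=\Gamma_1(c_1,c_2)$.}\]
Indeed, $j\le d_1\wedge d_2$, and both components of $\bar\rho(c_1,c_2)$ are at least $\frac12$. If $j>\bar c$, or if $j<d_1\wedge d_2\wedge\bar c$, then $\Phi_k(\bar\rho_k(d),\bar\rho_k(c_1,c_2))=-|j-\bar c|<0$ for $k=1,2$, against Theorem \ref{diss}. This is the minimization performed at the vertices in \cite{CS}, with flux limiter $\bar c$, and it agrees with \cite{Ba04,Sep}.

\subsection{Merges and diverges}
We finally consider incoming ends $1,\dots,M$ and an outgoing end $0$, all with $p_k=1$ and $q_k=0$. The only moves in the junction are the jumps, at rate $1$, from the last site of each incoming arc to the first site of the outgoing one.

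\begin{Proposition}\label{merge}
For this junction, $\Gamma(d)$ is the unique vector $j$ such that
\[j_0=\sum_{k=1}^Mj_k=d_0\wedge\sum_{k=1}^Md_k,\qquad j_k=d_k\wedge\lambda\quad\hbox{for $1\le k\le M$,}\]
for some $\lambda\ge0$.
\end{Proposition}

\begin{proof}
Set $j=\Gamma(d)$ and $\bar\rho=\bar\rho(d)$. We know that $j_0=\sum_{k\ge1}j_k$ and $j_0\le d_0$, so there is nothing to prove if $j_k=d_k$ for all $k\ge1$. Let then $k\ge1$ be such that $j_k<d_k$, whence $\bar\rho_k>\frac12$.

The set $\GG_x$ is invariant under permutations of the incoming ends. Comparing $\bar\rho$ with the vector obtained by exchanging $k$ and $l\ge1$, we get $\Phi(\bar\rho_k,\bar\rho_l)\ge0$. This excludes $\bar\rho_l>\bar\rho_k$, and gives $j_k\ge j_l$. The second formula follows, with $\lambda=\max_{l\ge1}j_l$.

The law which is Bernoulli of density $\frac12$ on the line formed by the arms $k$ and $0$, and leaves the other arms empty, is stationary. Hence $\GG_x$ contains the vector equal to $\frac12$ at $k$ and $0$, and null elsewhere. Comparing it with $\bar\rho$, we obtain
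\[j_0-\tfrac14+\Phi(\bar\rho_0,\tfrac12)\ge0 .\]
If $j_0<d_0$, then $\bar\rho_0>\frac12$ and the left hand side equals $2(j_0-\frac14)<0$. Therefore $j_0=d_0$, and the first formula follows as well.
\end{proof}

By exchanging particles and holes, the same formula holds for one arc splitting into $M$ arcs, with jump rate $1$ toward each. The hydrodynamic limit is thus explicit on any network made of such merges and diverges.

As a last example, take two lanes with entry rate $\alpha\le1$ merging into a lane with exit rate $\beta\le1$, which is the model studied in \cite{PK} by a mean field approximation. Theorem \ref{stat} and Proposition \ref{merge} prove that its stationary current converges to $2\hat f(\alpha)\wedge\hat f(\beta)$, where $f(a)=a(1-a)$.

\appendix

\section{The exclusion process on the line}

We consider the exclusion process on $\Z$ with jumps to the left at rate $p$ and to the right at rate $q$, where $p>q\ge0$. We set $r=p-q$ and $f(a)=r\,a(1-a)$. The first result is a particular case of the main theorem of \cite{BGRS}, see also \cite{Rez}.

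\begin{Theorem}\label{line}
Assume that the measures $n^{-1}\sum_i\eta^n_0(i)\,\delta_{i/n}$ of deterministic configurations converge vaguely to $\rho^0dy$. Then, for any $t>0$, the measures $n^{-1}\sum_i\eta^n_{nt}(i)\,\delta_{i/n}$ converge vaguely in probability to $\rho(t,\cdot)\,dy$, where $\rho$ is the entropy solution of $\rho_t-f(\rho)_y=0$ with datum $\rho^0$.
\end{Theorem}

\begin{Corollary}\label{uniform}
Set $V^n(t,y)=n^{-1}\sum_{i<ny}\eta_{nt}(i)$. For any $h>0$, $K>0$ and $y\in\R$,
\[V^n(h,y)-\inf_{|z|\le rh}\{V^n(0,y-z)+G(h,z)\}\to0\]
in probability, uniformly over the initial configurations supported in $[0,Kn]$.
\end{Corollary}

\begin{proof}
From any sequence of such configurations we can extract one for which $V^n(0,\cdot)$ converges uniformly to a function $V_0$ with $0\le V_0'\le1$. Mass is conserved by both the particles and the equation. Hence Theorem \ref{line} gives $V^n(h,y)\to\int_{-\infty}^y\rho(h,\cdot)$, with $\rho^0=V_0'$. By the Lax--Oleinik formula this integral equals $\min_z\{V_0(y-z)+G(h,z)\}$. The bounds on $V_0'$ allow us to restrict the minimum to $|z|\le rh$.
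\end{proof}

The second result is due to Liggett, see \cite[Chapter VIII, Section 3]{Lig}.

\begin{Theorem}\label{liggett}
Any translation invariant stationary measure of the process is a mixture $\int\nu_b\,\kappa(db)$. Any translation invariant stationary measure of two coupled processes $(\eta,\zeta)$ is carried by $\{\eta\le\zeta\}\cup\{\eta\ge\zeta\}$.
\end{Theorem}

\begin{thebibliography}{99}

\bibitem{ACD} {\sc B.~Andreianov, G.~M.~Coclite, C.~Donadello}, {\em Well-posedness for vanishing viscosity solutions of scalar conservation laws on a network}, Discrete Contin. Dyn. Syst., 37 (2017), pp.~5913--5942.

\bibitem{AKR} {\sc B.~Andreianov, K.~H.~Karlsen, N.~H.~Risebro}, {\em A theory of $L^1$-dissipative solvers for scalar conservation laws with discontinuous flux}, Arch. Ration. Mech. Anal., 201 (2011), pp.~27--86.

\bibitem{Ba04} {\sc C.~Bahadoran}, {\em Blockage hydrodynamics of one-dimensional driven conservative systems}, Ann. Probab., 32 (2004), pp.~805--854.

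\bibitem{Ba12} {\sc C.~Bahadoran}, {\em Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries}, Comm. Math. Phys., 310 (2012), pp.~1--24.

\bibitem{BGRS} {\sc C.~Bahadoran, H.~Guiol, K.~Ravishankar, E.~Saada}, {\em Strong hydrodynamic limit for attractive particle systems on $\Z$}, Electron. J. Probab., 15 (2010), pp.~1--43.

\bibitem{BSS} {\sc R.~Basu, V.~Sidoravicius, A.~Sly}, {\em Last passage percolation with a defect line and the solution of the slow bond problem}, arXiv:1408.3464.

\bibitem{BPB} {\sc J.~Brankov, N.~Pesheva, N.~Bunzarova}, {\em Totally asymmetric exclusion process on chains with a double-chain section in the middle: computer simulations and a simple theory}, Phys. Rev. E, 69 (2004), 066128.

\bibitem{BN} {\sc A.~Bressan, K.~T.~Nguyen}, {\em Conservation law models for traffic flow on a network of roads}, Netw. Heterog. Media, 10 (2015), pp.~255--293.

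\bibitem{Card} {\sc P.~Cardaliaguet}, {\em A note on contractive semi-groups on a 1:1 junction for scalar conservation laws and Hamilton--Jacobi equations}, preprint (2024).

\bibitem{CF} {\sc P.~Cardaliaguet, N.~Forcadel}, {\em Microscopic derivation of a traffic flow model with a bifurcation}, Arch. Ration. Mech. Anal., 248 (2024).

\bibitem{CFGM} {\sc P.~Cardaliaguet, N.~Forcadel, T.~Girard, R.~Monneau}, {\em Conservation law and Hamilton--Jacobi equations on a junction: the convex case}, arXiv:2311.07177.

\bibitem{CS} {\sc E.~Carlini, A.~Siconolfi}, {\em Numerical analysis of time-dependent Hamilton--Jacobi equations on networks}, arXiv:2310.06092.

\bibitem{CGP} {\sc G.~M.~Coclite, M.~Garavello, B.~Piccoli}, {\em Traffic flow on a road network}, SIAM J. Math. Anal., 36 (2005), pp.~1862--1886.

\bibitem{Dag} {\sc C.~F.~Daganzo}, {\em The cell transmission model, part II: network traffic}, Transportation Res. B, 29 (1995), pp.~79--93.

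\bibitem{EPK} {\sc B.~Embley, A.~Parmeggiani, N.~Kern}, {\em Understanding totally asymmetric simple-exclusion-process transport on networks: generic analysis via effective rates and explicit vertices}, Phys. Rev. E, 80 (2009), 041128.

\bibitem{Evans} {\sc L.~C.~Evans}, {\em Partial differential equations}, second edition, American Mathematical Society, Providence (2010).

\bibitem{GKS} {\sc N.~Georgiou, R.~Kumar, T.~Sepp\"al\"ainen}, {\em TASEP with discontinuous jump rates}, ALEA, 7 (2010), pp.~293--318.

\bibitem{HPS} {\sc K.~Han, B.~Piccoli, W.~Y.~Szeto}, {\em Continuous-time link-based kinematic wave model: formulation, solution existence, and well-posedness}, arXiv:1208.5141.

\bibitem{IM} {\sc C.~Imbert, R.~Monneau}, {\em Flux-limited solutions for quasi-convex Hamilton--Jacobi equations on networks}, Ann. Sci. \'Ec. Norm. Sup\'er., 50 (2017), pp.~357--448.

\bibitem{Jin} {\sc W.-L.~Jin}, {\em Continuous formulations and analytical properties of the link transmission model}, arXiv:1405.7080.

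\bibitem{Kru} {\sc S.~N.~Kru\v zkov}, {\em First order quasilinear equations in several independent variables}, Math. USSR Sb., 10 (1970), pp.~217--243.

\bibitem{LeF} {\sc P.~LeFloch}, {\em Explicit formula for scalar non-linear conservation laws with boundary condition}, Math. Methods Appl. Sci., 10 (1988), pp.~265--287.

\bibitem{Lig} {\sc T.~M.~Liggett}, {\em Interacting particle systems}, Springer, New York (1985).

\bibitem{MFR} {\sc M.~Musch, U.~S.~Fjordholm, N.~H.~Risebro}, {\em Well-posedness theory for nonlinear scalar conservation laws on networks}, Netw. Heterog. Media, 17 (2022), pp.~101--128.

\bibitem{NKP} {\sc I.~Neri, N.~Kern, A.~Parmeggiani}, {\em Totally asymmetric simple exclusion process on networks}, Phys. Rev. Lett., 107 (2011), 068702.

\bibitem{PK} {\sc E.~Pronina, A.~B.~Kolomeisky}, {\em Theoretical investigation of totally asymmetric exclusion processes on lattices with junctions}, J. Stat. Mech. (2005), P07010.

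\bibitem{Rez} {\sc F.~Rezakhanlou}, {\em Hydrodynamic limit for attractive particle systems on $\Z^d$}, Comm. Math. Phys., 140 (1991), pp.~417--448.

\bibitem{Sep} {\sc T.~Sepp\"al\"ainen}, {\em Hydrodynamic profiles for the totally asymmetric exclusion process with a slow bond}, J. Stat. Phys., 102 (2001), pp.~69--96.

\bibitem{Sic} {\sc A.~Siconolfi}, {\em Time-dependent Hamilton--Jacobi equations on networks}, J. Math. Pures Appl., 163 (2022), pp.~702--738.

\end{thebibliography}

\end{document}
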